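\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uni}{\mathcal{U}}
\newcommand{\hints}{\mathcal{H}}
\newcommand{\mech}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\samp}{sc}

\title{Private Release of Three-Way Marginals in Polynomial Time\\ via Record Compression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial time, purely differentially private mechanism that answers all 3-way marginals of a $d$-dimensional boolean dataset with worst case error $\alpha$ from $\tO(\min\{d/(\eps\alpha^2),\,d^2/(\eps\alpha)\})$ records. Up to logarithmic factors, this matches the lower bound for computationally unbounded mechanisms at every accuracy. It answers a question of Nikolov, and shows that the apparent hardness of third order tensor problems imposes no polynomial cost on this task. The mechanism repeatedly replaces each record by one of half the length, and publishes a correction that keeps the answers nearly unchanged. The same method gives nearly optimal efficient mechanisms for the third moment tensor of data in the Euclidean ball, and for marginals of every constant width under average error $\alpha\ge d^{-1/2}$.
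\end{abstract}

\section{Introduction}

Marginals, also known as contingency tables, are among the most common ways to publish statistics about people. A dataset $X=(x_1,\ldots,x_n)$ holds one record $x_j\in\{0,1\}^d$ for each person. For a set $S$ of attributes, the marginal query $q_S(X)$ is the fraction of records in which all attributes in $S$ equal $1$. We write $\Q_{w,d}$ for the workload of all $k=\binom dw$ marginals with $|S|=w$, and $\Q_{w,d}(X)\in\R^k$ for the vector of their answers. The width $w$ is a constant throughout.

We want to release this vector with pure differential privacy~\cite{DMNS}. A randomized mechanism $\mech$ is $\eps$-differentially private if
\[
 \Pr(\mech(X)\in E)\le e^\eps\Pr(\mech(X')\in E)
\]
for all events $E$ and all datasets $X,X'$ that differ in one record. Its worst case error on $X$ is $\E\|\mech(X)-\Q_{w,d}(X)\|_\infty$, and its average error is $k^{-1/2}\,\E\|\mech(X)-\Q_{w,d}(X)\|_2$, which is never larger. The sample complexities $\samp^{\ell_\infty}(\mech,\Q_{w,d},\alpha)$ and $\samp^{\ell_2}(\mech,\Q_{w,d},\alpha)$ are the dataset sizes from which on the respective error is at most $\alpha$ for every $X$. There are two basic questions.
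\begin{enumerate}
\item What is the smallest sample complexity of a private mechanism for $\Q_{w,d}$?
\item Can it be attained in time polynomial in $d$ and $n$?
\end{enumerate}

The first question is well understood. Nikolov~\cite{Nik} showed that the optimal sample complexity for average error is of order\footnote{We assume $d\ge\max\{3,w\}$, $\eps\in(0,1]$, and $\alpha\in(0,1/2]$. The symbol $\lesssim$ hides constants that depend at most on $w$, and $\tO$ also hides powers of $\log(d/\alpha)$. The lower bound in \eqref{eq:opt} holds for $d\ge10w$ and $\alpha$ below a constant depending on $w$; see \cite[Section 7.2]{Nik}.}
\begin{equation}\label{eq:opt}
 \min\left\{\frac{d}{\eps\alpha^2},\ \frac{d^{(w+1)/2}}{\eps\alpha}\right\}.
\end{equation}
Fitzsimons~\cite{Fit} and Zou~\cite{Zou} recently obtained the first term for worst case error, up to a factor $\log d$. These results come from mechanisms for arbitrary workloads, and their running time is at best polynomial in the size $2^d$ of the data universe.

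On the second question, Nikolov attained \eqref{eq:opt} in polynomial time for $w=2$. He singled out width three as open, observing that for $w\ge3$ there was neither an efficient optimal mechanism nor complexity theoretic evidence against one. The obstacle is the convex hull of the tensors $x^{\otimes3}$. The geometric mechanisms sample from this body or project onto it. However, linear optimization over it has no polynomial time constant factor approximation under standard assumptions~\cite{KN}, and it is believed to be hard even for random objectives. Efficient mechanisms therefore use semidefinite relaxations, following Dwork, Nikolov, and Talwar~\cite{DNT}. The best known relaxations have Gaussian width larger by a factor of about $d^{(w-2)/4}$. Cohen-Addad, d'Orsi, Epasto, Mirrokni, and Zhong~\cite{CDEMZ} used them for approximate differential privacy, and related the resulting loss to the conjectured hardness of tensor norms. Running Nikolov's mechanisms on these relaxations gives
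\begin{equation}\label{eq:old}
 \tO\left(\min\left\{\frac{d^{w/2}}{\eps\alpha^2},\ \frac{d^{3w/4}}{\eps\alpha}\right\}\right)
\end{equation}
for average error. This is the best efficient bound for pure privacy that we can extract from earlier work. For worst case error, direct noise addition needs on the order of $d^w/(\eps\alpha)$ records~\cite{SU}.

\paragraph{Results.}
Our main result is that, for width three, the answer to the second question is yes, up to logarithmic factors. This holds for all $\alpha$, and for the stronger of the two error measures.

\begin{theorem}\label{thm:main}
There is an $\eps$-differentially private mechanism $\mech$, with expected running time polynomial in $d$ and $n$, such that
\[
 \samp^{\ell_\infty}(\mech,\Q_{3,d},\alpha)\lesssim
 \min\left\{\frac{d\log^{9/2}d}{\eps\alpha^2},\ \frac{d^2\sqrt{\log d}}{\eps\alpha}\right\}.
\]
\end{theorem}

Tables that involve negated attributes are covered by appending the negations to each record. The output is a list of answers. This is unavoidable, since producing accurate private synthetic data is cryptographically hard already for $w=2$~\cite{UV}.

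Let us explain the first term, ignoring logarithms. A standard approach to query release trains an online learner on privately selected queries that it answers badly~\cite{HR,GRU,HLM}. Suppose that a record is described by $H$ bits and the learner needs $m$ rounds. By an efficient version of Zou's input smoothing~\cite{Zou}, the training can be made purely private with
\begin{equation}\label{eq:cost}
 n\approx\frac{\sqrt{Hm}}{\eps\alpha}
\end{equation}
records. We start with $H=d$. An exponential time learner has $m=d/\alpha^2$, which gives the optimal rate. The efficient learner that treats the tensor as $d$ separate matrices has $m=d^2/\alpha^2$, which loses a factor $\sqrt d$.

Our idea is to make $H$ fall while $m$ rises. We attach a learner to each record and show it a \emph{hint}, consisting of $h$ random coordinates of that record. With this help, $m=d^2/(h\alpha^2)$ rounds suffice for an efficient learner. After training, the average of the learners' predictions splits into two parts. The first lies in a convex set that can be learned in $m$ rounds without any hints, so we can publish it. The second is an average of tensors of the same form as the original ones, but each of them is now determined by a hint and by public information. We may therefore discard the records, keep only the hints, and solve the same problem on a smaller universe. If each hint has half the length of the record it replaces, then $Hm\approx d^2/\alpha^2$ in every step, and \eqref{eq:cost} is always $d/(\eps\alpha^2)$. After about $\log_2d$ steps the universe has $2d$ elements, and a noisy histogram finishes the job. No hard tensor problem is ever solved without the help of the data.

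Sampling one factor of a trilinear form and treating the other two by semidefinite programming is the idea behind the approximation algorithm of Khot and Naor~\cite{KN}. Our hints also resemble exhaustive sampling for dense constraint satisfaction problems~\cite{AKK}. The compression step, including its public correction, is the new ingredient.

The method also improves on \eqref{eq:old} for all larger widths.

\begin{theorem}\label{thm:wide}
For every fixed $w\ge3$ there are $\eps$-differentially private mechanisms $\mech_1,\mech_2$, with expected running time polynomial in $d$ and $n$, such that
\begin{align}
 \samp^{\ell_\infty}(\mech_1,\Q_{w,d},\alpha)&\lesssim
 \min\left\{\frac{d^{(\lfloor w/2\rfloor+1)/2}\log^{9/2}d}{\eps\alpha^2},\
 \frac{d^{(w+1)/2}\sqrt{\log d}}{\eps\alpha}\right\},\label{eq:wide-max}\\
 \samp^{\ell_2}(\mech_2,\Q_{w,d},\alpha)&\lesssim
 \min\left\{\tO\left(\frac{d}{\eps\alpha^2}+\frac{\sqrt d}{\eps\alpha^3}\right),\
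 \frac{d^{(w+1)/2}}{\eps\alpha}\right\}.\label{eq:wide-avg}
\end{align}
\end{theorem}

By \eqref{eq:opt}, the bound \eqref{eq:wide-avg} is optimal up to logarithmic factors when $\alpha\ge d^{-1/2}$, and up to a constant when $\alpha\le d^{-(w-1)/2}$. In particular, for any fixed average error, $\tO(d/\eps)$ records suffice in polynomial time at every constant width. We prove this by reducing width $w$ to $w$ problems of order three.

Our last application is the third order analogue of covariance estimation. For data in the Euclidean unit ball $B_2^d$, d'Orsi, Novikov, and McKelvie~\cite[Theorem 1.6]{DNM} showed that releasing the third moment tensor with pure privacy requires Frobenius error of order at least $\min\{d^2/(\eps n),\sqrt{d/(\eps n)},1\}$. We match this bound up to logarithmic factors in polynomial time.

\begin{theorem}\label{thm:moment}
There is an $\eps$-differentially private mechanism, with expected running time polynomial in $d$ and $n$, that on input $x_1,\ldots,x_n\in B_2^d$ outputs $\widehat T$ with $\E\|\widehat T-\frac1n\sum_jx_j^{\otimes3}\|_F\le\alpha$, and has sample complexity
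$\tO(\min\{d/(\eps\alpha^2),\,d^2/(\eps\alpha)\})$.
\end{theorem}

For $w\ge4$ we do not reach \eqref{eq:opt} in all regimes. We also do not settle the corresponding question for approximate differential privacy, where the optimal dependence on the dimension is $\sqrt d$~\cite{BUV}.

\section{Preliminaries}

Logarithms are natural. We treat matrices and tensors as vectors, so $\|\cdot\|_\infty$ is the largest absolute entry and $\|\cdot\|_F$ is the Euclidean norm. For $a\in\R^d$ and $M\in\R^\ell$, the array $a\otimes M\in\R^{d\times\ell}$ has entries $a_iM_c$. Standard basis vectors are denoted $e_i$.

\subsection{Averages and Differential Privacy}

We work with several finite universes $\uni$, always of size $N\ge2$. For $f:\uni\to\R^k$ and $X=(u_1,\ldots,u_n)\in\uni^n$ we write $f(X)=\frac1n\sum_jf(u_j)$.

We use the following standard facts~\cite{DR}. Privacy parameters add under adaptive composition. Privacy is preserved by post-processing, and by averaging over randomness that is independent of the data. Adding independent Laplace noise of scale $2/\eps$ to the counts of a histogram is $\eps$-differentially private.

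If $Y_1,\ldots,Y_B$ are independent random vectors in $[-b,b]^k$, then Hoeffding's lemma gives
\begin{equation}\label{eq:hoeffding}
 \E\Big\|\frac1B\sum_{j=1}^B(Y_j-\E Y_j)\Big\|_\infty\le b\sqrt{\frac{2\log(2k)}B}.
\end{equation}

We count arithmetic operations on real numbers, and assume exact sampling from standard distributions. \emph{Efficient} means expected time polynomial in $n$, $\log N$, and the dimensions of the vectors involved. All our universes are product sets, from which uniform samples can be drawn efficiently. Functions on a universe are represented by efficient algorithms and are never tabulated.

\subsection{Online Learners}

\begin{definition}\label{def:learn}
A compact convex set $K=-K\subseteq[-1,1]^\ell$ is \emph{$D$-learnable} if there is a deterministic polynomial time algorithm with the following property. Given a rate $\eta>0$, a horizon $m$ (in unary), and pairs $(\gamma_1,c_1),\ldots,(\gamma_{t-1},c_{t-1})\in\R\times[\ell]$, it outputs $M_t\in K$, and for every sequence of $m$ pairs and every $M\in K$,
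\begin{equation}\label{eq:regret}
 \sum_{t=1}^m\gamma_t\,(M-M_t)_{c_t}\le\frac D\eta+\eta\sum_{t=1}^m\gamma_t^2 .
\end{equation}
\end{definition}

Let $\Gamma_r$ be the set of upper right $r\times r$ blocks of positive semidefinite $2r\times2r$ matrices with diagonal entries at most $1$. It is a compact, convex, symmetric subset of $[-1,1]^{r\times r}$, and it contains $bc^\top$ for all $b,c\in[-1,1]^r$. The next lemma is known in essence. The log-determinant regularizer in its proof is due to Christiano~\cite{Chr}, following work of Hazan, Kale, and Shalev-Shwartz~\cite{HKS}.

\begin{lemma}\label{lm:learn}
The cube $[-1,1]^d$ is $2d$-learnable, and $\Gamma_r$ is $17r$-learnable.
\end{lemma}
\begin{proof}
Suppose that $\Psi$ is $\mu$-strongly convex with respect to $\|\cdot\|_\infty$ on a compact convex set, and that its values there differ by at most $R$. The follow-the-regularized-leader rule plays the maximizer of $\sum_{s<t}\gamma_sM_{c_s}-\Psi(M)/\eta'$. Its regret is at most $R/\eta'+(\eta'/\mu)\sum_t\gamma_t^2$ \cite[Theorem 2.11]{SS}. Take $\eta'=\mu\eta/2$. For the sets below, convex programming finds a feasible point within $m^{-1/2}$ of the maximizer in polynomial time. Playing that point adds at most $m^{-1/2}\sum_t|\gamma_t|\le\frac1{2\eta}+\frac\eta2\sum_t\gamma_t^2$ to the regret. Thus \eqref{eq:regret} holds with $D=2R/\mu+1/2$.

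For the cube take $\Psi(a)=\|a\|_2^2/2$, with $R=d/2$ and $\mu=1$. For $\Gamma_r$, run the rule on the full $2r\times2r$ matrix $Y$ with $\Psi(Y)=-\log\det(I+Y)$. Since $0\le\log\det(I+Y)\le\tr Y$, we can take $R=2r$. With $S=I+Y$, the second derivative of $\Psi$ in a symmetric direction $\Delta$ is $\|S^{-1/2}\Delta S^{-1/2}\|_F^2$. Moreover,
\[
 |\Delta_{ij}|\le\|S^{1/2}e_i\|_2\,\|S^{-1/2}\Delta S^{-1/2}\|_F\,\|S^{1/2}e_j\|_2
 \le2\|S^{-1/2}\Delta S^{-1/2}\|_F ,
\]
so we can take $\mu=1/4$.
\end{proof}

\section{Training Learners with Pure Privacy}

In this section we prove a precise form of \eqref{eq:cost}. Zou~\cite{Zou} showed that a lower bound on the second derivative of a log-likelihood can be turned into pure privacy by a sparse perturbation of the input histogram. We use this principle with a different perturbation, which takes only a constant expected number of uniform samples from the universe.

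Let $P_\nu$, for $\nu\in\R^\uni$, be positive and uniformly bounded probability densities with respect to a common measure. We think of $P_\nu$ as the output distribution of an algorithm run on the real valued histogram $\nu$. The family has \emph{curvature at most $\rho$} if, for every output $o$, every $\nu$, and all $u,u'\in\uni$, the function
\[
 t\mapsto\log P_{\nu+t(e_u-e_{u'})}(o)+\rho t^2/2
\]
is convex.

\begin{lemma}\label{lm:smooth}
Let $\theta\in(0,1/2]$, $\Lambda=\log(N^2/\theta)$, and $\tau=2\Lambda/\eps$. Draw $J\ge0$ with $\Pr(J=j)=(1-\theta)\theta^j$, draw independent uniform elements $v_1,v_1',\ldots,v_J,v_J'$ of $\uni$, and set $Z=\tau\sum_{j\le J}(e_{v_j}-e_{v_j'})$. If the family $P$ has curvature at most $\rho=\eps^2/(2\Lambda)$, then sampling from $P_{\nu+Z}$, where $\nu$ is the histogram of the dataset, is $\eps$-differentially private.
\end{lemma}
\begin{proof}
Fix an output $o$, and let $F(\nu)=\E P_{\nu+Z}(o)$ be its density under the mechanism. Fix $v=e_u-e_{u'}$. With probability $\theta/N^2$ we have $J\ge1$ and $(v_1,v_1')=(u,u')$. Conditionally on this event, $Z$ is distributed as $\tau v$ plus a fresh copy of $Z$. Hence $F(\nu+\tau v)\le e^\Lambda F(\nu)$.

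By H\"older's inequality, a mixture of log-convex functions is log-convex. Therefore $\phi(t)=\log F(\nu+tv)+\rho t^2/2$ is convex. Since $\tau\ge1$,
\[
 \log\frac{F(\nu+v)}{F(\nu)}\le\phi(1)-\phi(0)\le\frac{\phi(\tau)-\phi(0)}\tau
 \le\frac\Lambda\tau+\frac{\rho\tau}2=\eps .
\]
Any two neighboring histograms differ by such a vector $v$.
\end{proof}

A first consequence is that Gaussian noise needs only a rare modification to become purely private. This gives the terms proportional to $1/\alpha$ in our theorems.

\begin{lemma}\label{lm:gauss}
For any $f:\uni\to B_2^k$ there is an efficient $\eps$-differentially private mechanism whose output $Y$ satisfies
\[
 \E\|Y-f(X)\|_2\lesssim\frac{\sqrt{k\log N}}{\eps n},\qquad
 \E\|Y-f(X)\|_\infty\lesssim\frac{\sqrt{\log(2k)\log N}}{\eps n}.
\]
\end{lemma}
\begin{proof}
Let $P_\nu$ be Gaussian with mean $\frac1n\sum_u\nu_uf(u)$ and covariance $\sigma^2I$. This family has curvature at most $4/(n\sigma)^2$. Apply Lemma~\ref{lm:smooth} with $\theta=1/N$, so that $\Lambda=3\log N$, and with $\sigma=\sqrt{8\Lambda}/(\eps n)$. The output is $f(X)+\sigma G+W$, where $G$ is standard Gaussian and
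\[
 \E\|W\|_2\le\frac{2\tau\,\E J}{n}\le\frac{24\log N}{N\eps n}\lesssim\frac1{\eps n}.
\]
Both bounds follow from $\E\|G\|_2\le\sqrt k$ and $\E\|G\|_\infty\le\sqrt{2\log(2k)}$.
\end{proof}

We turn to training. As in~\cite{Fit,Zou}, the mechanism selects signed queries and never measures their values. A \emph{transcript} is a sequence $(\zeta_1,q_1),\ldots,(\zeta_m,q_m)$ of elements of $\{\pm1\}\times[k]$. The feature we need is that predictions may depend on the private records.

\begin{definition}\label{def:student}
A \emph{student} assigns to each round $t$, each value of the first $t-1$ entries of the transcript, and each $u\in\uni$ a prediction $g_t(u)=\E_\omega\,g_t(u;\omega)$. Here $g_t(u;\omega)\in[-3,3]^k$ is efficiently computable, and $\omega$ is an efficiently samplable seed whose distribution does not depend on $u$ or on the transcript. The student has \emph{regret at most $R\ge0$} against $f$ on $X$ if, for every transcript,
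\[
 \frac1m\sum_{t=1}^m\zeta_t\,\big(f(X)-g_t(X)\big)_{q_t}\le R .
\]
\end{definition}

\begin{lemma}\label{lm:train}
Fix $f:\uni\to[-1,1]^k$, a student, and $\beta\in(0,1]$. If
\begin{equation}\label{eq:train}
 n\ge\frac{12\log(2k)\sqrt{m\log(4N^2/\beta)}}{\eps\beta},
\end{equation}
then there is an efficient $\eps$-differentially private mechanism that outputs a transcript with the following property. For every $X$ on which the student has regret at most $R$ against $f$,
\[
 \E\Big\|f(X)-\frac1m\sum_{t=1}^mg_t(X)\Big\|_\infty\le R+3\beta .
\]
The mechanism does not depend on $R$.
\end{lemma}
\begin{proof}
Let $\lambda=\log(2k)/\beta$ and $B=\lceil72\log(2k)/\beta^2\rceil$. Draw $B$ independent seeds for each round, and let $\hat g_t(u)$ be the average of $g_t(u;\omega)$ over the seeds of round $t$. For $\nu\in\R^\uni$, let $P_\nu$ be the distribution of the transcript in which $(\zeta_t,q_t)=(\zeta,q)$ with conditional probability proportional to
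\begin{equation}\label{eq:select}
 \exp\Big(\frac{\lambda\zeta}n\sum_u\nu_u\big(f(u)-\hat g_t(u)\big)_q\Big).
\end{equation}
This is the exponential mechanism~\cite{MT}. We apply Lemma~\ref{lm:smooth} to this family with $\theta=\beta/4$. The perturbed histogram has at most $n+2J$ nonzero entries, so the mechanism is efficient.

To prove privacy, fix the seeds and a transcript. The functions $\hat g_t$ then do not depend on $\nu$. Along a direction $e_u-e_{u'}$, each exponent in \eqref{eq:select} is affine with slope at most $8\lambda/n$ in absolute value. The second derivative of the logarithm of the normalizing constant is a variance of these slopes, so it is at most $64\lambda^2/n^2$. Summing over the rounds, the curvature is at most $64m\lambda^2/n^2$. By \eqref{eq:train} this is at most $\eps^2/(2\Lambda)$. Thus the mechanism is private for every choice of seeds.

To prove accuracy, first condition on $J=0$. The seeds of round $t$ are independent of the earlier rounds, so \eqref{eq:hoeffding} gives $\E\|\hat g_t(X)-g_t(X)\|_\infty\le\beta/2$. When one of $2k$ options is chosen with probability proportional to $\exp(\lambda\cdot\text{score})$, the expected score is at least the maximum minus $\log(2k)/\lambda=\beta$. Hence
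\[
 \E\,\zeta_t\big(f(X)-g_t(X)\big)_{q_t}\ge\E\|f(X)-\hat g_t(X)\|_\infty-\tfrac32\beta
 \ge\E\|f(X)-g_t(X)\|_\infty-2\beta .
\]
Averaging over $t$, and using the regret bound and the triangle inequality, we get expected error at most $R+2\beta$. The event $J>0$ has probability $\beta/4$, and the error never exceeds $4$.
\end{proof}

Only the transcript is released in Lemma~\ref{lm:train}. The accurate vector $\frac1m\sum_tg_t(X)$ still depends on the data. In the next section we arrange for it to depend on less of each record.

\section{The Compression Mechanism}

Throughout this section, $K\subseteq[-1,1]^\ell$ is $D$-learnable with $D\ge d$. We put $k=d\ell$, and write the coordinates in a transcript as $q_t=(i_t,c_t)\in[d]\times[\ell]$. We also fix an integer $1\le h\le d$ and an accuracy $\beta\in(0,1]$, and set
\begin{equation}\label{eq:m}
 m=\left\lceil\frac{8Dd}{h\beta^2}\right\rceil .
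\end{equation}

\subsection{Learning from a Hint}

A \emph{hint} is an element $z=((j_1,s_1),\ldots,(j_h,s_h))$ of $\hints_h=([d]\times\{\pm1\})^h$. For $a\in[-1,1]^d$, let $\pi_a$ be the distribution on hints under which the $h$ pairs are independent, $j_p$ is uniform, and $\E[s_p\mid j_p]=a_{j_p}$. A sample from $\pi_a$ can be computed from $a$ and a seed made of $h$ uniform indices and $h$ uniform numbers in $[0,1]$. Note that $\pi_0$ is the uniform distribution, and involves no data. Define
\[
 y(z)=\frac dh\sum_{p=1}^hs_pe_{j_p}\in\R^d .
\]
For $z\sim\pi_a$ we have
\begin{equation}\label{eq:moments}
 \E\,y(z)=a,\qquad \E\,y(z)_i^2=\frac dh+\frac{h-1}h\,a_i^2\le\frac{2d}h .
\end{equation}

Given a transcript, let $M_t(z)\in K$ be the output of the learner for $K$ with rate $\eta=\sqrt{Dh/(2dm)}$ on the pairs $(\zeta_s\,y(z)_{i_s},\,c_s)$, $s<t$. Let
\[
 I_t(a)=\E_{z\sim\pi_a}\big[y(z)\otimes M_t(z)\big].
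\]
Although $y(z)$ can have large entries, these predictions are bounded. They also compete with comparators that depend arbitrarily on the hint.

\begin{lemma}\label{lm:hint}
Let $a\in[-1,1]^d$.
\begin{enumerate}
\item[(i)] $I_t(a)$ is the expectation of a random array in $[-1,1]^{d\times\ell}$ that is efficiently computable from $a$, the first $t-1$ entries of the transcript, and an independent seed.
\item[(ii)] For every transcript and every function $F:\hints_h\to K$,
\[
 \frac1m\sum_{t=1}^m\zeta_t\Big(\E_{z\sim\pi_a}[y(z)\otimes F(z)]-I_t(a)\Big)_{i_t,c_t}\le\beta .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The point $M_t(z)$ does not change when the pairs in $z$ are permuted. Therefore
\[
 I_t(a)_{i,c}=\frac dh\sum_{p=1}^h\E\big[s_p\mathbf 1\{j_p=i\}M_t(z)_c\big]
 =\E\big[s_1M_t(z)_c\bigm|j_1=i\big].
\]
For (i), draw for each $i$ one hint conditioned on $j_1=i$, and put $s_1M_t(z)$ in row $i$.

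For (ii), fix the transcript. For each $z$, inequality \eqref{eq:regret} gives
\[
 \sum_t\zeta_t\,y(z)_{i_t}\big(F(z)-M_t(z)\big)_{c_t}\le\frac D\eta+\eta\sum_ty(z)_{i_t}^2 .
\]
Take expectations over $z\sim\pi_a$ and divide by $m$. By \eqref{eq:moments} and \eqref{eq:m}, the right hand side becomes at most $D/(\eta m)+2\eta d/h=\sqrt{8Dd/(hm)}\le\beta$.
\end{proof}

We would like to replace $y(z)$ by its mean $a$ in these predictions. This changes them, because $M_t(z)$ is correlated with $y(z)$. The next lemma shows that the change always lies in a set that does not depend on $a$. Let
\[
 \mathcal B=\big\{\E_{z\sim\pi_0}[y(z)\otimes F(z)]\ :\ F:\hints_h\to K\big\}.
\]
This is a Minkowski sum of compact convex sets, so it is compact and convex. By Lemma~\ref{lm:hint}(ii), the predictions $I_t(0)$, which anyone can estimate from the transcript, compete with every element of $\mathcal B$.

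\begin{lemma}\label{lm:sym}
For every $a\in[-1,1]^d$ and every $F:\hints_h\to K$,
\[
 \E_{z\sim\pi_a}\big[(y(z)-a)\otimes F(z)\big]\in2\mathcal B .
\]
\end{lemma}
\begin{proof}
Call this array $A$. For $V\in\R^{d\times\ell}$, define $\|v\|_V=\max_{M\in K}\langle V,v\otimes M\rangle$. Since $K=-K$, this is a seminorm on $\R^d$. Maximizing separately for each $z$ shows that
\[
 \max_{A'\in\mathcal B}\langle V,A'\rangle=\E_{z\sim\pi_0}\|y(z)\|_V .
\]
Let $z,z'\sim\pi_a$ be independent, and let $\xi_1,\ldots,\xi_h$ be independent uniform signs. By Jensen's inequality, and because exchanging the $p$-th pairs of $z$ and $z'$ preserves their joint distribution,
\begin{align*}
 \langle V,A\rangle\le\E\|y(z)-a\|_V\le\E\|y(z)-y(z')\|_V
 &=\frac dh\,\E\Big\|\sum_p\xi_p(s_pe_{j_p}-s'_pe_{j'_p})\Big\|_V\\
 &\le\frac{2d}h\,\E\Big\|\sum_p\xi_ps_pe_{j_p}\Big\|_V .
\end{align*}
The pairs $(j_p,\xi_ps_p)$ form a sample from $\pi_0$, so the last expression is $2\max_{A'\in\mathcal B}\langle V,A'\rangle$. Thus no hyperplane separates $A$ from $2\mathcal B$.
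\end{proof}

\subsection{The Compression Step}

Suppose that we want to release $f(X)$, where $f(u)=a(u)\otimes M(u)$ for public maps $a:\uni\to[-1,1]^d$ and $M:\uni\to K$. Algorithm~\ref{alg:compress} reduces this to a problem of the same form on the universe $\hints_h$. It first learns a new second factor, and then learns a new first factor together with the public correction.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\State Run the mechanism of Lemma~\ref{lm:train} for $f$ with the student $g_t(u)=I_t(a(u))$, and publish the transcript. It defines $M'(z)=\frac1m\sum_tM_t(z)$.
\State Run the mechanism of Lemma~\ref{lm:train} for $f$ again, starting a new transcript, with the student
\[
 g_t(u)=\E_{z\sim\pi_{a(u)}}\big[a_t(z)\otimes M'(z)\big]+2I_t(0).
\]
Here $I_t(0)$ refers to the new transcript, and $a_t(z)$ is the output of the learner for $[-1,1]^d$ with rate $\sqrt{2d/m}$ on the pairs $(\zeta_sM'(z)_{c_s},\,i_s)$, $s<t$. Publish the transcript. It defines $a'(z)=\frac1m\sum_ta_t(z)$ and $L^*=\frac2m\sum_tI_t(0)$.
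\State From the second transcript, compute and publish an estimate $L$ with $\E\|L-L^*\|_\infty\le\beta$.
\State Replace each record $u_j$ by an independent hint $z_j\sim\pi_{a(u_j)}$. Keep $X'=(z_1,\ldots,z_n)$ secret.
\end{algorithmic}
\caption{One compression step}\label{alg:compress}
\end{algorithm}

\begin{lemma}\label{lm:compress}
Suppose that \eqref{eq:train} holds with $m$ as in \eqref{eq:m}. Then Algorithm~\ref{alg:compress} is efficient, and what it publishes is $2\eps$-differentially private. The maps $a':\hints_h\to[-1,1]^d$ and $M':\hints_h\to K$ are efficiently computable from the two transcripts alone, and $f'(z)=a'(z)\otimes M'(z)$ satisfies
\[
 \E\|f(X)-L-f'(X')\|_\infty\le12\beta .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:hint}(i), both students satisfy Definition~\ref{def:student}. The same lemma and \eqref{eq:hoeffding} show that $L$ can be computed by averaging $O(\log(2k)/\beta^2)$ samples. Privacy follows from Lemma~\ref{lm:train} by composition and post-processing. To evaluate $M'(z)$ and $a'(z)$ we replay the two learners, and their averaged outputs lie in $K$ and $[-1,1]^d$ by convexity. It remains to bound the error.

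Consider the first run. For a record $u$, apply Lemma~\ref{lm:hint}(ii) with $a=a(u)$ and the constant function $F=M(u)$. By \eqref{eq:moments}, the comparator is $f(u)$. Averaging over the records shows that the first student has regret at most $\beta$. Its average prediction is
\[
 A=\frac1n\sum_{j=1}^n\E_{z\sim\pi_{a(u_j)}}\big[y(z)\otimes M'(z)\big],
\]
so by Lemma~\ref{lm:train} the quantity $\Delta=\|f(X)-A\|_\infty$ satisfies $\E\Delta\le4\beta$.

Now condition on the first transcript. By Lemma~\ref{lm:sym} and the convexity of $\mathcal B$, there is $A_0\in\mathcal B$ with
\[
 A=\frac1n\sum_{j=1}^n\E_{z\sim\pi_{a(u_j)}}\big[a(u_j)\otimes M'(z)\big]+2A_0 .
\]
The array $A_0$ is used only in the analysis. For the second student we obtain
\[
 f(X)-g_t(X)=\big(f(X)-A\big)
 +\frac1n\sum_{j=1}^n\E_{z\sim\pi_{a(u_j)}}\big[(a(u_j)-a_t(z))\otimes M'(z)\big]
 +2\big(A_0-I_t(0)\big).
\]
Fix any second transcript, take the entry $(i_t,c_t)$, multiply by $\zeta_t$, and average over $t$. The first term contributes at most $\Delta$. The second contributes at most $\beta$, because for every $j$ and $z$, Lemma~\ref{lm:learn} gives
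\[
 \frac1m\sum_t\zeta_tM'(z)_{c_t}\big(a(u_j)-a_t(z)\big)_{i_t}\le\sqrt{\frac{8d}m}\le\beta .
\]
Here we used $|M'(z)_{c_t}|\le1$ and $m\ge8D/\beta^2\ge8d/\beta^2$. The third term contributes at most $2\beta$, by Lemma~\ref{lm:hint}(ii) with $a=0$. So the second student has regret at most $\Delta+3\beta$. Applying Lemma~\ref{lm:train} and then averaging over the first transcript, we get
\[
 \E\Big\|f(X)-L^*-\frac1n\sum_{j=1}^n\E_{z\sim\pi_{a(u_j)}}f'(z)\Big\|_\infty\le\E\Delta+6\beta\le10\beta .
\]
Replacing $L^*$ by $L$ adds at most $\beta$. The hints $z_j$ are drawn after both transcripts are fixed. Hence, by \eqref{eq:hoeffding}, replacing the average of expectations by $f'(X')$ adds at most $\sqrt{2\log(2k)/n}$. This is at most $\beta$, by \eqref{eq:train} and $m\ge\beta^{-2}$.
\end{proof}

The new factors lie in $[-1,1]^d$ and $K$ themselves, with no dilation. For this reason errors only add up when the step is repeated. A constant factor loss per step would have cost a power of $d$ in total.

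\section{Instantiation of the Compression Mechanism}

\begin{theorem}\label{thm:general}
Let $K\subseteq[-1,1]^\ell$ be $D$-learnable with $D\ge d$. Let $a:\uni\to[-1,1]^d$ and $M:\uni\to K$ be maps on a universe of size $N$, and let $f(u)=a(u)\otimes M(u)$. There is an efficient $\eps$-differentially private mechanism whose output $Y$ satisfies $\E\|Y-f(X)\|_\infty\le\alpha$, provided that
\begin{equation}\label{eq:general}
 n\ge C\,\frac{\sqrt{D\,(\log N+d\log(d/\alpha))}\;\log^3(d)\,\log(d\ell)}{\eps\alpha^2}
\end{equation}
for an absolute constant $C$.
\end{theorem}
\begin{proof}
Let $s=\lfloor\log_2d\rfloor+1$, and let $h_p=2^{s-p}$ for $p=1,\ldots,s$, so that $d/2<h_1\le d$ and $h_s=1$. Put $\beta=\alpha/(12s+1)$ and $\eps'=\eps/(2s+1)$. Start with $X_0=X$ and $f_0=f$. In step $p$, apply Algorithm~\ref{alg:compress} to $X_{p-1}$ and $f_{p-1}$ with parameters $h_p$, $\beta$, and $\eps'$. This produces a public array $L_p$, a public map $f_p$ on $\hints_{h_p}$, and a secret dataset $X_p$.

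The last universe $\hints_1$ has $2d$ elements. Add Laplace noise of scale $2/\eps'$ to the histogram of $X_s$, call the result $\tilde\nu$, and output
\[
 Y=\sum_{p=1}^sL_p+\frac1n\sum_{z\in\hints_1}\tilde\nu_z\,f_s(z).
\]

We first check \eqref{eq:train} in each step. Let $m_p$ be the value of \eqref{eq:m} in step $p$, and let $N_p$ be the size of the universe of $X_{p-1}$. In the first step,
\[
 m_1\log(4N_1^2/\beta)\lesssim\frac D{\beta^2}\big(\log N+\log(1/\beta)\big).
\]
For $p\ge2$ we have $N_p=(2d)^{2h_p}$, and the length of the hint cancels:
\[
 m_p\log(4N_p^2/\beta)\lesssim\frac{Dd}{h_p\beta^2}\big(h_p\log d+\log(1/\beta)\big)
 \le\frac{Dd\log(d/\beta)}{\beta^2}.
\]
Since $1/(\eps'\beta^2)\lesssim\log^3(d)/(\eps\alpha^2)$ and $\log(d/\beta)\lesssim\log(d/\alpha)$, condition \eqref{eq:general} implies \eqref{eq:train}, with $\eps'$ in place of $\eps$, in every step.

To prove privacy, fix in advance the seeds used in line 4 of Algorithm~\ref{alg:compress}, one for each individual and each step. Given these seeds and everything published before step $p$, the $j$-th record of $X_{p-1}$ is a deterministic function of the $j$-th record of $X$. So, for any fixed value of the earlier published outputs, neighboring inputs lead to datasets $X_{p-1}$ that differ in at most one record, and to the same public maps. Step $p$ is therefore $2\eps'$-differentially private as a function of $X$. In the same way, the final histogram is $\eps'$-differentially private. Adaptive composition gives $\eps$-differential privacy for every choice of the seeds, and hence for random seeds.

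For accuracy, we telescope and apply Lemma~\ref{lm:compress} conditionally on the earlier steps:
\[
 \E\|Y-f(X)\|_\infty\le\sum_{p=1}^s\E\|f_{p-1}(X_{p-1})-L_p-f_p(X_p)\|_\infty+\frac{4d}{\eps'n}
 \le12s\beta+\beta=\alpha .
\]
The bound $4d/(\eps'n)\le\beta$ on the Laplace noise follows from \eqref{eq:general} and $D\ge d$.

Finally, the factors of $f_p$ are computed from the two transcripts of step $p$ alone, without evaluating any earlier map. So the running time is a sum of $s$ polynomial terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of \eqref{eq:wide-max}]
Theorem~\ref{thm:main} is the case $w=3$ of \eqref{eq:wide-max}. Let $\uni=\{0,1\}^d$ and $k=\binom dw$. Lemma~\ref{lm:gauss}, applied to $\Q_{w,d}(x)/\sqrt k$ and rescaled, gives worst case error $\lesssim\sqrt{kd\log d}/(\eps n)$. This proves the second term.

For the first term we may assume $\alpha\ge d^{-w}$, since otherwise the second term is smaller. Let $r=d^{\lfloor w/2\rfloor}$, and set
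\[
 a(x)=x,\qquad M(x)=x^{\otimes\lfloor w/2\rfloor}\big(x^{\otimes(w-1-\lfloor w/2\rfloor)}\big)^\top ,
\]
padding $M(x)$ with zero columns to make it an $r\times r$ matrix. Then $M(x)\in\Gamma_r$, and every width-$w$ marginal is an entry of $(a\otimes M)(X)$. By Lemma~\ref{lm:learn}, Theorem~\ref{thm:general} applies with $D=17r$ and $\ell=r^2$. It gives sample complexity $\lesssim\sqrt{rd}\,\log^{9/2}(d)/(\eps\alpha^2)$.
\end{proof}

\section{Efficient Mechanisms for Third Moments and Wider Marginals}

We first transfer Theorem~\ref{thm:general} from cubes to Euclidean balls.

\begin{lemma}\label{lm:euclid}
Let $r\ge d$, let $a:\uni\to B_2^d$ and $b,c:\uni\to B_2^r$, and let $f(u)=a(u)\otimes b(u)\otimes c(u)$. There is an efficient $\eps$-differentially private mechanism whose output $Y$ satisfies $\E\|Y-f(X)\|_F\le\alpha$, provided that
\[
 n\ge C\,\frac{\sqrt{r(d+\log N)}\,\log^C(r/\alpha)}{\eps\alpha^2}
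\]
for an absolute constant $C$.
\end{lemma}
\begin{proof}
Apply a public, uniformly random orthogonal transformation to each of the three factors. Let $\kappa=\sqrt{2\log(12r/\alpha)}$. Clip the coordinates of the first factor to absolute value at most $\kappa/\sqrt d$, and those of the other two to absolute value at most $\kappa/\sqrt r$.

A coordinate of a uniformly random unit vector in $\R^p$ exceeds $\kappa/\sqrt p$ in absolute value with probability at most $2e^{-\kappa^2/2}$. So clipping affects a given record with probability at most $6re^{-\kappa^2/2}=\alpha/2$. When it does, it moves each entry of the record's tensor towards zero, and thus changes that tensor by at most $1$ in Frobenius norm. The expected change in the average is therefore at most $\alpha/2$.

Each clipped tensor has the form $\frac{\kappa^3}{r\sqrt d}\,\tilde a(u)\otimes\widetilde M(u)$ with $\tilde a(u)\in[-1,1]^d$ and $\widetilde M(u)\in\Gamma_r$. Use Theorem~\ref{thm:general} to estimate $(\tilde a\otimes\widetilde M)(X)$ with worst case error $\alpha/(2\kappa^3)$. There are $dr^2$ entries, so after rescaling the expected Frobenius error is at most $\alpha/2$. Finally, undo the orthogonal transformations.
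\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Round each coordinate of each record towards zero, to a multiple of $\alpha/(6\sqrt d)$. This keeps $x$ in $B_2^d$, moves it by at most $\alpha/6$, and moves $x^{\otimes3}$ by at most $\alpha/2$. Let $\uni$ consist of all grid points in $[-1,1]^d$, so that $\log N\lesssim d\log(d/\alpha)$, and let $a(u)=u/\max\{1,\|u\|_2\}$. We estimate the average of $a(u)^{\otimes3}$ with error $\alpha/2$. Lemma~\ref{lm:euclid} with $r=d$ gives the first term of the bound, and Lemma~\ref{lm:gauss} with $k=d^3$ gives the second.
\end{proof}

To handle width $w$ under average error, we merge the factors of $x^{\otimes w}$ one at a time, and after each merge we project onto a subspace of dimension $r$. This is the tensor train construction of Oseledets~\cite{Ose}. We find the subspace from a random sample of columns, in the spirit of Frieze, Kannan, and Vempala~\cite{FKV}, and releasing this sample is a problem of order three.

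The next lemma shows that the sample is representative. It uses the matrix Chernoff bound~\cite{Tro} in the following form. If $Y_1,\ldots,Y_r$ are independent $p\times p$ matrices with $0\preceq Y_l\preceq RI$ and $\E Y_l=I$, then $\frac1r\sum_lY_l\succeq\frac12I$ with probability at least $1-pe^{-r/(8R)}$.

\begin{lemma}\label{lm:columns}
Let $\Sigma\succeq0$ be a $p\times p$ matrix, and let $b$ be a random vector that always satisfies $bb^\top\preceq\Sigma$. Let $b_1,\ldots,b_r$ be independent copies of $b$, and let $\beta\in(0,1]$. With probability at least $1-pe^{-r\beta^2/16}$,
\[
 \E\,bb^\top\preceq\frac2r\sum_{l=1}^rb_lb_l^\top+\beta^2\Sigma .
\]
\end{lemma}
\begin{proof}
Restrict to the range of $\Sigma$, which contains $b$. Let $H=\E\,bb^\top+\beta^2\Sigma$ and $Y_l=H^{-1/2}(b_lb_l^\top+\beta^2\Sigma)H^{-1/2}$. Then $\E Y_l=I$. Also $Y_l\preceq2\beta^{-2}I$, because $b_lb_l^\top+\beta^2\Sigma\preceq2\Sigma\preceq2\beta^{-2}H$. So, with the stated probability, $\frac1r\sum_lb_lb_l^\top+\beta^2\Sigma\succeq H/2$. Rearranging gives the claim.
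\end{proof}

\begin{proof}[Proof of \eqref{eq:wide-avg}]
The second term follows from Lemma~\ref{lm:gauss} applied to $\Q_{w,d}(x)/\sqrt k$ with $k=\binom dw$.

For the first term, let $v(x)=x/\sqrt d\in B_2^d$ and $T=\frac1n\sum_jv(x_j)^{\otimes w}$. The marginals are entries of $d^{w/2}T$, and $\binom dw\ge(d/w)^w$. It therefore suffices to estimate $T$ with expected Frobenius error $4w\beta$, where $\beta=\alpha/(4w^{1+w/2})$. Let
\[
 r=\max\{d,\lceil C'\beta^{-2}\log(d/\beta)\rceil\},
\]
with the constant $C'$ large enough that $rd\,e^{-r\beta^2/16}\le\beta$.

For $s=0,\ldots,w-1$ we construct a public map $\varphi_s:\{0,1\}^d\to B_2^r$ and a public linear map $E_s:\R^r\to(\R^d)^{\otimes s}$ of operator norm at most $1$. They define the tensor
\[
 T_s=\frac1n\sum_{j=1}^n\big(E_s\varphi_s(x_j)\big)\otimes v(x_j)^{\otimes(w-s)} .
\]
We start with $\varphi_0(x)=e_1$ and $E_0=e_1^\top$, so that $T_0=T$.

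In step $s\in\{1,\ldots,w\}$, put $\Phi(x)=\varphi_{s-1}(x)\otimes v(x)\in B_2^{rd}$, and define
\[
 A=\frac1n\sum_j\Phi(x_j)\big(v(x_j)^{\otimes(w-s)}\big)^\top,\qquad
 \Sigma=\frac1n\sum_j\Phi(x_j)\Phi(x_j)^\top .
\]
Then $\|A\|_F\le1$, $\tr\Sigma\le1$, and $T_{s-1}=(E_{s-1}\otimes I)A$ after reshaping. For $c\in[d]^{w-s}$, let $\chi_c(x)\in\{0,1\}$ be the product of the coordinates of $x$ listed in $c$, and let $b_c=\frac1n\sum_j\chi_c(x_j)\Phi(x_j)$. For uniformly random $c$ we have $\E\,b_cb_c^\top=AA^\top$. By the Cauchy--Schwarz inequality, $b_cb_c^\top\preceq\Sigma$ for every $c$.

Draw public, independent, uniform $c_1,\ldots,c_r\in[d]^{w-s}$, and set
\[
 \psi(x)=r^{-1/2}\big(\chi_{c_1}(x),\ldots,\chi_{c_r}(x)\big)\in B_2^r,\qquad
 A'=r^{-1/2}(b_{c_1},\ldots,b_{c_r})\in\R^{rd\times r}.
\]
The matrix $A'$ is a rearrangement of the entries of $(v\otimes\varphi_{s-1}\otimes\psi)(X)$. Use Lemma~\ref{lm:euclid}, with privacy parameter $\eps/w$, to publish $\widehat A$ with $\E\|\widehat A-A'\|_F\le\beta$.

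If $s<w$, let $W\in\R^{rd\times r}$ have orthonormal columns whose span contains the columns of $\widehat A$. Define $\varphi_s(x)=W^\top\Phi(x)$ and $E_s=(E_{s-1}\otimes I)W$. With $\Pi=I-WW^\top$ we have $T_{s-1}-T_s=(E_{s-1}\otimes I)\Pi A$ and $\Pi\widehat A=0$. By Lemma~\ref{lm:columns}, except with probability $\beta$ we have $AA^\top\preceq2A'A'^\top+\beta^2\Sigma$, and then
\[
 \|\Pi A\|_F^2\le2\|\Pi A'\|_F^2+\beta^2\le2\|A'-\widehat A\|_F^2+\beta^2 .
\]
In all cases $\|\Pi A\|_F\le1$. Hence $\E\|T_{s-1}-T_s\|_F\le\sqrt2\beta+\beta+\beta\le4\beta$.

If $s=w$, then $A$ is a single column, and $A=A'\mathbf 1/\sqrt r$, where $\mathbf 1$ is the all-ones vector. We output $\widehat T=(E_{w-1}\otimes I)\widehat A\,\mathbf 1/\sqrt r$, which satisfies $\E\|\widehat T-T_{w-1}\|_F\le\beta$.

Summing over the steps gives $\E\|\widehat T-T\|_F\le4w\beta$. The data are accessed only through the $w$ calls to Lemma~\ref{lm:euclid}, so the mechanism is $\eps$-differentially private. It is efficient, since everything else is linear algebra in polynomial dimension. The number of records required is
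\[
 \tO\left(\frac{\sqrt{rd}}{\eps\alpha^2}\right)=\tO\left(\frac d{\eps\alpha^2}+\frac{\sqrt d}{\eps\alpha^3}\right).
\]
This completes the proof of Theorem~\ref{thm:wide}.
\end{proof}

\end{document}
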